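\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\P{\mathbb P}
\def\Gm{\mathbb G_m}\def\Ga{\mathbb G_a}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cF{\mathcal F}\def\cV{\mathcal V}\def\cL{\mathcal L}
\def\GL{\mathrm{GL}}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Sym}{Sym}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\title{\uppercase{Differential Galois groups in a pencil and unitary values of sections}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider a linear differential system, of any rank and with any singularities, which depends algebraically on one parameter. We prove that its differential Galois group is the generic one at every value of the parameter of sufficiently large degree over the field of definition. With several parameters, the hypersurfaces along which the group drops have bounded degree. Both conclusions are best possible in form.

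We also prove that a pencil of Fuchsian systems with constant exponents and infinite generic group has only finitely many members all of whose solutions are algebraic.

The main step is a uniform bound for the number of points at which a section of the universal vector extension of an abelian scheme over a curve meets the maximal compact subgroup. It uses o-minimality and Hodge theory, and no heights. An appendix deals with the specialization of formal exponents.
\end{abstract}

\section{Introduction}

In \cite{Hr}, E. Hrushovski proved an analogue of Hilbert's irreducibility theorem for linear differential equations: in a one-parameter family, infinitely many specializations preserve the differential Galois group. R. Feng and M. Wibmer \cite{FW} extended this to any number of parameters. These results produce good values of the parameter, but leave open how large the set of bad values can be. We answer this question in codimension one.

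\medskip

{\bf Families and their groups}. Let $K$ be a field of characteristic zero, $S$ a geometrically irreducible variety over $K$, and $k=K(S)$. We consider a system
\begin{equation}\label{E.system}
\frac{dy}{dx}=My,\qquad M\in \mathrm{Mat}_n(k(x)).
\end{equation}
Fix $x_0\in\Q$ at which $M$ is regular, and let $Y\in\GL_n(k[[x-x_0]])$ be the fundamental matrix with $Y(x_0)=I$. In this basis the differential Galois group over $\bar k(x)$ is an algebraic subgroup $G\subset\GL_n$, defined over $k$. After shrinking $S$, it is the generic fibre of a smooth group scheme $\cG\subset\GL_{n,S}$, and $M,Y$ can be specialized at each $t\in S(\bar K)$.

Let $G_t$ be the Galois group of the specialized system in the basis $Y_t$. After shrinking $S$ again we have $G_t\subset\cG_t$ (see \cite{Go}, \cite{Ka}, or Lemma \ref{L.dim} below). We call $t$ {\it exceptional} if $G_t\ne\cG_t$. This happens exactly when the transcendence degree of the entries of $Y_t$ is smaller than the generic one.

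\medskip

{\bf Earlier results}. By \cite{FW}, a point $t$ is not exceptional if specialization at $t$ is injective on two finitely generated groups. The first is an additive group of functions. The second is a group of sections of an abelian scheme. (Both live on a finite cover of $S$.)

When $S$ is a curve, the first condition can fail only at points of bounded degree. The second can fail at points of arbitrarily large degree, because a non-torsion section of a non-isotrivial elliptic scheme has infinitely many torsion values.

\medskip

{\bf Goals}. We show that the failure of the second condition never produces exceptional points of large degree.

\begin{theorem}\label{T.main}
Suppose that $S$ is a curve. There is a number $D$, depending only on \eqref{E.system}, such that $G_t=\cG_t$ for every $t\in S(\bar K)$ with $[K(t):K]>D$.
\end{theorem}

{\bf An example}. Take $K=\Q$ and the diagonal system with solutions $e^{x},e^{tx},\ldots,e^{t^Dx}$. Its exceptional values are exactly the algebraic numbers of degree at most $D$. So nothing more than bounded degree can be asserted in general.

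\medskip

For several parameters we obtain the following.

\begin{corollary}\label{C.main}
Let $k=K(t_1,\ldots,t_m)$. The irreducible polynomials $P\in K[t_1,\ldots,t_m]$ such that the generic point of $\{P=0\}$ is exceptional have bounded degree.
\end{corollary}

\begin{proof}[Deduction of the corollary]
Put $K_i=K(t_j:j\ne i)$. If $P$ involves $t_i$, then by Gauss's lemma the generic point of $\{P=0\}$ is a point of degree $\deg_{t_i}P$ on the $t_i$-line over $K_i$. Theorem \ref{T.main}, applied over $K_i$, bounds this degree.
\end{proof}

{\bf Higher codimension?} There is no such bound in codimension two. Consider the second order equation over $\Q(a,b)(x)$ with solutions
\begin{equation}\label{E.pell}
\exp\Big(\pm\int\frac{(x+b)\,dx}{\sqrt{x^4+x+a}}\Big).
\end{equation}
The Pell equation for $x^4+x+a$ is unsolvable for transcendental $a$, and solvable for infinitely many algebraic $a$ (see \cite{MZ1}). For each of the latter, Abel's classical formula gives a value of $b$ for which \eqref{E.pell} is algebraic. These numbers $a$ have bounded height \cite{Sil}, so their degrees tend to infinity. By Theorem \ref{T.main} the resulting points $(a,b)$ are even Zariski-dense in the plane. We do not describe the exceptional locus in codimension two or more.

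\subsection{Constant exponents}

M. Singer \cite{Si} studied families with prescribed local data. He showed that the locus with a given Galois group is constructible for a large class of groups, though not for all. Example \eqref{E.pell} shows the kind of difficulty which arises. For second order equations it cannot arise along a curve, by part (ii) of the next result.

\begin{theorem}\label{T.fuchs}
Suppose that $S$ is a curve, that \eqref{E.system} has only regular singularities, and that its local exponents are constant, that is, lie in $\bar K$. The singular points may move with the parameter.

{\rm (i)} If $G$ is infinite, there are only finitely many $t$ for which all solutions of the specialized system are algebraic.

{\rm (ii)} If the character group of $G^0$ has rank at most one, for instance if $G\subset\mathrm{SL}_2$, there are only finitely many exceptional $t$.
\end{theorem}

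The function $x^t$ shows that the exponents must be constant in (i). The pair $\exp\int\alpha$, $\exp(t\int\alpha)$, with $\alpha=dx/\sqrt{x^3-1}$, shows that the hypothesis on the rank is needed in (ii).

\subsection{Logarithmic differentials and the universal vector extension}

The proofs pass through two results which may be of independent use.

\medskip

(1) {\bf Logarithmic differentials}. Let $S$ be a curve and $C$ a smooth projective geometrically connected curve over $k$, with specializations $C_t$. We call a differential {\it logarithmic} if it equals $df/f$ for some rational function $f$, over the algebraic closure of the constants.

\begin{theorem}\label{T.log}
Let $\omega_1,\ldots,\omega_r$ be rational differentials on $C$, no non-trivial $\Z$-linear combination of which is logarithmic.

{\rm (a)} Their specializations have the same property at every $t\in S(\bar K)$ of sufficiently large degree over $K$.

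{\rm (b)} If $r=1$ and $\omega_1$ has at most simple poles, with constant residues, this holds at all but finitely many $t$.
\end{theorem}

The idea of reducing the specialization problem to such relations, by isolating the toric part of the group, is due to Hrushovski \cite{Hr} (see also \cite{Si}, \cite{FW}). We give a direct proof of the form of this reduction that we need.

\medskip

(2) {\bf Unitary values of sections}. Let $A\to S$ be an abelian scheme over a smooth complex algebraic curve, and let $A^\natural$ be its universal vector extension \cite{MM}. Analytically
$$
A_t^\natural=H_1(A_t,\C)/H_1(A_t,\Z).
$$
Thus a section of $A^\natural$ has locally a holomorphic logarithm with values in $H_1(A_t,\C)$. The maximal compact subgroup of $A_t^\natural$ is $H_1(A_t,\R)/H_1(A_t,\Z)$. We call its points {\it unitary}. They include the torsion points.

\begin{theorem}\label{T.unitary}
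Let $\Lambda$ be a finitely generated group of algebraic sections of $A^\natural\to S$. There is a number $N$ such that each $\lambda\in\Lambda$ either has a locally constant real logarithm, or takes a unitary value at no more than $N$ points of $S(\C)$.
\end{theorem}

In particular the non-zero elements of $\Lambda$ have a bounded number of zeros. This is false for sections of $A$ itself.

\medskip

(3) {\bf Relative Manin--Mumford}. The idea of replacing torsion by the maximal compact subgroup is due to Corvaja, Masser and Zannier \cite{CMZ}, who treated curves in an additive extension of a fixed elliptic curve. Jones and Schmidt \cite{JS} obtained uniform bounds for products of elliptic curves by means of Pfaffian functions.

In families, Schmidt \cite{Sc} and Masser--Zannier \cite{MZ2} proved finiteness theorems for the torsion values of one section, using heights and point counting. These are the closest precedents for Theorem \ref{T.log}(b). For Theorem \ref{T.main} we need a bound which is uniform over all of $\Lambda$. The results on linear relations in abelian schemes \cite{BC}, \cite{BCGT} do not provide it, since a single relation in an elliptic factor is not an unlikely intersection on a curve.

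Our proof gives no explicit value for $N$ or $D$.

\section{Proofs}

From now on $S$ is a curve. The data of Theorems \ref{T.main}, \ref{T.fuchs} and \ref{T.log} are defined over a finitely generated field $K_0\subset K$. A point which is not algebraic over $K_0$ is a generic point, and for it there is nothing to prove. So we assume that $K$ is finitely generated, and we embed it in $\C$.

We may replace $K$ by a finite extension, and $S$ by a finite cover or a dense affine open subset. We call this {\it refining}. It removes finitely many points and changes degrees by a bounded factor. We shall use the following remark several times.

\medskip

$(*)$ {\it The zeros of the non-zero functions in a fixed finite-dimensional $K$-subspace of $k$ have bounded degree over $K$.}

\medskip

Indeed, such a function has a bounded number of zeros, and they form a Galois-stable set.

We first deduce Theorem \ref{T.main} from Theorem \ref{T.log}(a). For basic differential Galois theory we refer to \cite{PS}.

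\begin{lemma}\label{L.dim}
For all but finitely many $t$ we have $G_t\subset\cG_t$, with equality if and only if $\dim G_t=\dim G$.
\end{lemma}

\begin{proof}
Let $Z\subset\mathbb A^1\times\GL_n$ be the Zariski closure of $(x,Y)$ over $k$. It is geometrically irreducible, because $k[[x-x_0]]\otimes_k\bar k$ is a domain. Its generic fibre over the $x$-line is a $G$-torsor, so $\dim Z=1+\dim G$.

The fibre of $Z$ over $x_0$ is $G$. It clearly contains $G$. Conversely, let $(x_0,h)\in Z$. The ideal of $Z$ is stable near $x_0$ under the derivation defined by \eqref{E.system}, so by Taylor's formula it vanishes on $(x,Yh)$. Thus $Y$ and $Yh$ lie in the same torsor, and $h\in G$.

Now spread $Z$ out over $S$. For almost all $t$, the fibre $Z_t$ is irreducible of dimension $1+\dim G$ and meets $x=x_0$ in $\cG_t$. It contains the Zariski closure of $(x,Y_t)$, which has dimension $1+\dim G_t$ and meets $x=x_0$ in $G_t$. The lemma follows.
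\end{proof}

{\bf Passing to a connected group}. Put $\Gamma=G^0$. The algebraic closure of $\bar k(x)$ in $\bar k(x,Y)$ is the function field $L$ of a curve $C$. The inclusion $L\subset\bar k((x-x_0))$ singles out a point $c_0\in C$ above $x_0$.

Over $L$ the Galois group is $\Gamma$, and $Y$ is a point of a $\Gamma$-torsor in $\GL_n$. This torsor has an $L$-point $T$, since $\Gamma$ is connected and $L$ is a $C_1$-field (this is the Kolchin--Kovacic reduction, see \cite[Ch.~1]{PS}). Hence
$$
\Phi:=T^{-1}Y\in\Gamma\big(\bar k((x-x_0))\big).
$$
The Galois group acts by $\Phi\mapsto\Phi h$, and $d\Phi\,\Phi^{-1}$ is a rational differential on $C$ with values in $\Lie\Gamma$.

After refining, all these objects are defined over $k$ and can be specialized at every $t$, and the fibres $C_t$ and $\Gamma_t$ are smooth and connected. Let $\Delta_t\subset\Gamma_t$ be the Galois group of $\Phi_t$ over $L_t=\C(C_t)$. Then $\dim\Delta_t=\dim G_t$. By Lemma \ref{L.dim} we may therefore assume that
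\begin{equation}\label{E.exc}
t\ \hbox{is exceptional}\iff\Delta_t\ne\Gamma_t .
\end{equation}

After refining we also have an isomorphism
$$
(\chi_1,\ldots,\chi_r,\alpha_1,\ldots,\alpha_s):\Gamma/[\Gamma,\Gamma]\longrightarrow\Gm^r\times\Ga^s
$$
which specializes to the corresponding isomorphism for each $\Gamma_t$. Indeed, for almost all $t$ the kernel of the specialized map on $\Gamma_t$ is connected, and its Lie algebra is the derived algebra of $\Lie\Gamma_t$.

Let $V_0$ be the representation of $\Gamma$ with basis $e_0,\ldots,e_s$ given by $\gamma e_0=e_0$ and $\gamma e_i=e_i+\alpha_i(\gamma)e_0$. Put $d=\dim\Gamma$. By Jordan's theorem there is a number $J$ such that each finite subgroup of $\GL_d(\C)$ has an abelian subgroup of index at most $J$. We set
$$
V=V_0\oplus\bigoplus_{1\le j\le J,\ 1\le l\le d}\Sym^j\big(\textstyle\bigwedge^l\Lie\Gamma\big).
$$

\begin{lemma}\label{L.group}
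Let $\Delta$ be a proper closed subgroup of $\Gamma_t$. Then either $\Delta$ stabilizes a line in $V_t$ which is not $\Gamma_t$-stable, or some non-trivial character of $\Gamma_t$ is trivial on $\Delta$.
\end{lemma}

\begin{proof}
Suppose first that there is a subspace $\mathfrak m\subset\Lie\Gamma_t$ which is not an ideal and whose $\Delta$-orbit has at most $J$ elements. The product of the Pl\"ucker vectors of these elements spans a $\Delta$-stable line in $V_t$. If this line were $\Gamma_t$-stable, then by unique factorization $\Gamma_t$ would permute the factors up to scalars. Being connected, it would stabilize $\mathfrak m$, which is false. So the first alternative holds.

If $\Lie\Delta$ is not an ideal, we take $\mathfrak m=\Lie\Delta$. Otherwise $\Delta^0$ is normal. The non-trivial connected group $\Gamma_t/\Delta^0$ then has a quotient $Q$ which is simple adjoint, or $\Ga$, or $\Gm$. The image of $\Delta$ in $Q$ is finite.

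If $Q$ is simple, a subgroup of $\Delta$ of index at most $J$ stabilizes a line in $\Lie Q$. We take for $\mathfrak m$ the inverse image of this line.

If $Q=\Ga$, some non-zero $\sum c_i\alpha_i$ vanishes on $\Delta$. Then $\sum c_ie_i$ is fixed by $\Delta$, and its line is not $\Gamma_t$-stable.

If $Q=\Gm$, a power of the quotient map gives the second alternative.
\end{proof}

The next lemma is proved in the appendix.

\begin{lemma}\label{L.formal}
Let $B$ be an $m\times m$ matrix with entries in $\mathcal O(S)((z))$. Consider the equation
\begin{equation}\label{E.formal}
w'-Bw=-ew,
\end{equation}
where the unknown $w$ is a vector of power series with $w(0)\ne0$ and the unknown $e$ is a Laurent series. After refining, there is a finite set $R\subset\mathcal O(S)$ with the following property: for each $t\in S(\C)$, every solution of the specialized equation has $\Res e=\theta(t)$ for some $\theta\in R$. Moreover each $\theta\in R$ equals $\Res e$ for some solution with coefficients in an extension of $k$.
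\end{lemma}

\begin{lemma}\label{L.lines}
If $t$ has sufficiently large degree, every $\Delta_t$-stable line in $V_t$ is $\Gamma_t$-stable.
\end{lemma}

\begin{proof}
Let $\Psi$ be the image of $\Phi$ in $\GL(V)$ and put $\Theta=d\Psi\,\Psi^{-1}$. After refining, the poles of $\Theta$ lie along disjoint sections $P_1,\ldots,P_q$. We choose a local parameter along each $P_i$, and let $R_i$ be the set which Lemma \ref{L.formal} attaches to the expansion of $\Theta$ there.

Let $v$ span a $\Delta_t$-stable line. The ratios of the coordinates of $\Psi_tv$ are Galois-invariant, so $\Psi_tv=fw$, where $f$ is a scalar and $w$ is a vector with entries in $L_t$. Then
$$
dw-\Theta_tw=-\eta w,
$$
where $\eta=df/f$ is a rational differential on $C_t$.

At a point $P\in C_t$ with local parameter $z$, write $w=z^{\nu_P}w_P$ with $w_P$ regular and non-zero at $P$. Then $w_P$ satisfies the same equation with $\eta_P=\eta+\nu_P\,dz/z$ in place of $\eta$. In particular $\eta_P$ is regular at $P$ if $\Theta_t$ is. The residue theorem gives
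$$
\nu:=\sum_P\nu_P=\sum_P\Res_P\eta_P=\theta_1(t)+\cdots+\theta_q(t),\qquad\theta_i\in R_i .
$$
If $t$ has large degree, $(*)$ shows that $\theta_1+\cdots+\theta_q-\nu$ vanishes identically. Hence $|\nu|\le\nu_0$, with $\nu_0$ independent of $t$.

Let $p$ be the genus of $C$. The divisor $\sum\nu_PP+(\nu_0+p)c_0$ has degree at least $p$. By Riemann--Roch we can therefore multiply $w$ by a function so that its entries lie in $H^0(C_t,\mathcal O((\nu_0+p)c_0))$. After refining, these spaces form a vector bundle on $S$.

Consider all triples $(t,[v],[w])$, with $w$ of this form, such that $w\wedge\Psi_tv=0$. They form a closed subset of a projective scheme over $S$, since each Laurent coefficient gives a bihomogeneous equation. Over the generic point of $S$ the Galois group is $\Gamma$, so there the equation forces $[v]$ to be $\Gamma$-stable. Thus the constructible set of triples for which $[v]$ is not $\Gamma_t$-stable has empty generic fibre. It lies above finitely many $t$.
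\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T.main}]
The $\omega_i=d\chi_i(\Phi)/\chi_i(\Phi)$ are rational differentials on $C$. If $\sum a_i\omega_i$ is logarithmic, then $\prod\chi_i(\Phi)^{a_i}$ lies in $L$. So $\prod\chi_i^{a_i}$ is trivial on $\Gamma$, and all $a_i$ vanish. Thus Theorem \ref{T.log} applies to the $\omega_i$.

Let $t$ be exceptional and of large degree. By \eqref{E.exc} and Lemmas \ref{L.group} and \ref{L.lines}, some non-trivial character $\prod\chi_i^{a_i}$ is trivial on $\Delta_t$. Its value at $\Phi_t$ lies in $L_t$, so the specialization of $\sum a_i\omega_i$ is logarithmic. This contradicts Theorem \ref{T.log}(a).
\end{proof}

\subsection{Proof of Theorem \ref{T.fuchs}}

Every representation of $\Gamma\subset\GL_n$ is obtained from the standard one by sums, tensor products, duals and subquotients. So the corresponding system on $C$ has regular singularities and constant exponents. This has two consequences. The $\omega_i$ have at most simple poles, with constant residues. Also, by the last assertion of Lemma \ref{L.formal}, the elements of the sets $R_i$ are exponents modulo $\Z$, hence constant.

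The proof of Lemma \ref{L.lines} therefore no longer needs $(*)$, and that lemma holds outside a finite set. Let $t$ be an exceptional point outside this set. By Lemma \ref{L.group}, a non-trivial character is trivial on $\Delta_t$. In particular $r\ge1$.

If $G_t$ is finite, or if $r=1$, it follows that $\chi_1$ has finite order on $\Delta_t$. Then a non-zero multiple of the specialization of $\omega_1$ is logarithmic. By Theorem \ref{T.log}(b) there are only finitely many such $t$. This proves (i) and (ii).\qed

\subsection{Proof of Theorem \ref{T.log}}\label{S.log}

We first fix some notation. For an abelian scheme $A$ over a complex curve $S$, let $H_\Z$ be the local system of the groups $H_1(A_t,\Z)$. Let $\cH$ be the associated algebraic vector bundle, with its Gauss--Manin connection $\nabla$. Let $\cF\subset\cH$ be the Hodge subbundle, so that $\Lie A=\cH/\cF$.

By a {\it logarithm} we mean a multivalued holomorphic section $\beta$ of $\cH$, whose determinations differ by sections of $H_\Z$, with these two properties:

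\smallskip

(L1) $\nabla\beta$ is an algebraic section of $\cH\otimes\Omega^1_S$;

(L2) the image of $\beta$ in $\cH/(\cF+H_\Z)=A$ is an algebraic section.

\smallskip

The logarithm of an algebraic section of $A^\natural$ has these properties (see \cite{MM} and the appendix of \cite{BP}). We shall prove Theorem \ref{T.unitary} for any finitely generated group of logarithms in this sense.

\medskip

Now let $A$ be the Jacobian scheme of $C$, so that $H_\Z$ has fibres $H^1(C_t,\Z)$. After refining, the poles of the $\omega_i$ lie on a union $\Sigma$ of disjoint sections, and the coefficients of their principal parts are regular on $S$.

Let $\omega$ be a differential with at most simple poles, all on $\Sigma$, and with constant integer residues. Take the class of $\omega_t/2\pi i$ in $H^1(C_t\setminus\Sigma_t,\C)$. Subtract from it a locally constant integral class which takes the same values on small loops around the points of $\Sigma_t$. We obtain
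$$
\beta_\omega(t)\in H^1(C_t,\C),
$$
which is well defined and additive in $\omega$ modulo $H^1(C_t,\Z)$.

This is a logarithm. Property (L1) holds because the Gauss--Manin connection of the open curves is algebraic. Property (L2) holds because the image of $\beta_\omega$ in the Jacobian is, up to sign, the class of the residue divisor of $\omega$.

The differential $\omega_t$ is logarithmic if and only if all its periods lie in $2\pi i\Z$, that is, if and only if $\beta_\omega(t)$ is integral. Taking $t$ transcendental over $K$, we find:
\begin{equation}\label{E.const}
\hbox{if $\beta_\omega$ is constant and integral, then $\omega$ is logarithmic.}
\end{equation}

{\it Proof of} (a). Let $a\in\Z^r$ be non-zero, and suppose that $\omega=\sum a_i\omega_i$ becomes logarithmic at a point $t$ of large degree. At $t$, the coefficients of the polar terms of order at least two vanish, and the residues are integers. By $(*)$ the same equalities hold identically. So $a$ belongs to the subgroup $\Lambda\subset\Z^r$ of the combinations with at most simple poles and constant integer residues.

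The logarithm $\beta_\omega$ is integral at $t$ and at all conjugates of $t$ over $K$. By \eqref{E.const} it is not constant. Theorem \ref{T.unitary}, applied to $\Lambda$, gives $[K(t):K]\le N$.

\smallskip

{\it Proof of} (b). If a non-zero multiple of $\omega_1$ becomes logarithmic at some point, the residues of $\omega_1$ are rational. Let $\omega$ be a non-zero multiple of $\omega_1$ with integer residues. Then $\beta_\omega$ is rational at every point in question. If there were infinitely many such points, $\beta_\omega$ would be constant and rational by Theorem \ref{T.unitary}. Applying \eqref{E.const} to a multiple of $\omega$ gives a contradiction.\qed

\subsection{Proof of Theorem \ref{T.unitary}}

We use the following standard facts.

\smallskip

(H1) The Gauss--Manin connection has regular singularities and quasi-unipotent local monodromy \cite{De1}, \cite{Sch}.

(H2) The monodromy representation on $H_\C$ is semisimple, and the identity component of the Zariski closure of its image is a semisimple group \cite[4.2.6, 4.2.9]{De2}.

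(H3) In a polarizable variation of Hodge structure over an algebraic curve, the Hodge components of a global flat section are flat. This is the theorem of the fixed part \cite[7.22]{Sch}.

\smallskip

By a {\it sector} we mean a region of the universal cover $\tilde S$ on which $0<|z|<\epsilon$ and $\arg z$ ranges in a bounded interval, where $z$ is a local parameter at a puncture. By (H1) and (L1), the coordinates of a logarithm in a flat frame are, on a small sector, finite sums
\begin{equation}\label{E.nilsson}
\sum z^{a}(\log z)^{b}h_{a,b}(z),\qquad a\in\Q,\quad b\in\Z_{\ge0},
\end{equation}
with each $h_{a,b}$ holomorphic at $0$.

The essential point is the following.

\begin{lemma}\label{L.arc}
A logarithm which is real along a real-analytic arc is constant.
\end{lemma}

\begin{proof}[Deduction of the theorem from the lemma]
Let $\beta_1,\ldots,\beta_r$ be logarithms of generators of $\Lambda$. Cover $S(\C)$ by finitely many relatively compact discs and images of small sectors. On each piece choose a flat integral frame and determinations of the $\beta_i$. By \eqref{E.nilsson}, their coordinates are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DM}. Hence on each piece the sets
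$$
\{t:\ \mathrm{Im}\,(a_1\beta_1(t)+\cdots+a_r\beta_r(t))=0\},\qquad a\in\R^r,
$$
form a definable family. The finite sets in this family have bounded cardinality. Each infinite one contains an analytic arc, by analytic cell decomposition. For $a\in\Z^r$ the lemma then shows that $\sum a_i\beta_i$ is constant and real.
\end{proof}

We now prove Lemma \ref{L.arc}. We trivialize $H_\Z$ on $\tilde S$. Then $\beta:\tilde S\to H_\C$ is holomorphic, and for $\gamma\in\pi_1(S)$ we have
$$
\beta(\gamma t)=\rho(\gamma)\beta(t)+n_\gamma,\qquad n_\gamma\in H_\Z,
$$
where $\rho$ is the monodromy. Suppose that $\beta$ is real on an arc $I$ and is not constant. We are free to shrink $I$, and to replace $S$ by a finite cover or an open subset.

Let $E\subset H_\C$ be the span of the differences $\beta(t)-\beta(t')$, and let $m=\dim E\ge1$. The space $E$ is stable under monodromy. It is already spanned by the differences with $t,t'\in I$, so it is defined over $\R$.

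\medskip

{\bf The unitary part}. Put $W=\bigcap_{t\in\tilde S}\cF_t$. This subspace of $H_\C$ is stable under monodromy. Fix a polarization. It gives a monodromy-stable decomposition
$$
H_\C=W\oplus\overline W\oplus W',
$$
where $W'$ is the orthogonal complement of $W\oplus\overline W$. This decomposition is orthogonal for the Hodge norm at every $t$. On $W$ and $\overline W$ the Hodge norm is independent of $t$ and invariant under monodromy. Let $\beta^+$ and $\beta^-$ be the components of $\beta$ in $W$ and $\overline W$.

The component $\beta^-$ is bounded on sectors. To see this, we pass to a ramified cover of a small disc around the puncture, over which $A$ has semistable reduction. There the period matrix has the form $\tau(z)=\tau_0(z)+B\log z/2\pi i$, with $\tau_0$ holomorphic and $B\ge0$, and $\mathrm{Im}\,\tau$ is bounded below by a positive definite matrix. Some positive multiple $j\sigma$ of the section $\sigma$ in (L2) extends to the semiabelian model. So $j\sigma$ is the exponential of a section $\ell$ of the Lie algebra which is holomorphic at $z=0$. The squared Hodge norm of $\ell$ is a constant times ${}^t\bar\ell\,(\mathrm{Im}\,\tau)^{-1}\ell$, which is bounded. Finally, on a sector $j\beta^-$ differs by a constant from the $\overline W$-component of $\ell$.

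We claim that it suffices to prove:
\begin{equation}\label{E.goal}
E\subset W\oplus\overline W,\quad\hbox{and $\beta^+$ is bounded on sectors.}
\end{equation}
Indeed, put $u=\beta^+-\overline{\beta^-}$, a harmonic function with values in $W$. Since the $n_\gamma$ are real, $u(\gamma t)=\rho(\gamma)u(t)$. So $\|u\|^2$ is a function on $S$, and it is bounded if \eqref{E.goal} holds. In a local coordinate $z$,
$$
\frac{\partial^2\|u\|^2}{\partial z\,\partial\bar z}=\Big\|\frac{d\beta^+}{dz}\Big\|^2+\Big\|\frac{d\beta^-}{dz}\Big\|^2 .
$$
A bounded subharmonic function on an algebraic curve is constant. Hence $\beta^+$ and $\beta^-$ are constant. As $E\subset W\oplus\overline W$, the function $\beta$ is constant, a contradiction.

We prove \eqref{E.goal} in two cases.

\medskip

\centerline{{\bf FIRST CASE}: $m=1$.}

\medskip

Write $\beta=\beta_0+fv$, where $\beta_0$ is constant, $f$ is a scalar function and $v\ne0$ is real. By (H2) the monodromy on the line $E$ is finite. Passing to a cover, we may assume that $v$ is invariant. By (H3) we then have $v=v_1+\bar v_1$ with $0\ne v_1\in W$. Thus $E\subset W\oplus\overline W$.

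Up to constants, $\beta^-=f\bar v_1$ and $\beta^+=fv_1$. The first is bounded on sectors, so the second is too.

\medskip

\centerline{{\bf SECOND CASE}: $m\ge2$.}

\medskip

Let $\overline S$ be the curve $S$ with the conjugate complex structure. The Schwarz reflection in $I$ is a holomorphic map $\varphi$ from a small disc in $S$ to $\overline S$. It satisfies $\bar f\circ\varphi=f$ for every holomorphic $f$ which is real on $I$.

\medskip

{\bf The reflection is algebraic}. Let $\cV$ be the space of functions spanned by $1$ and the coordinates of $\beta$. It is stable under monodromy, and $\cV/\C$ is dual to $E$.

Choose non-constant functions $\xi\in\C(S)$ and $\zeta\in\C(\overline S)$, and put $\partial=d/d\xi$ and $\psi=\zeta\circ\varphi$. Let $\cL$ be the monic operator in $\partial$, of order $m+1$, with kernel $\cV$. Its coefficients are single-valued ratios of Wronskian-type determinants, so by \eqref{E.nilsson} they lie in $\C(S)$.

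Since $\cV$ has a basis which is real on $I$, we have $\cV=\varphi^*\overline{\cV}$. Hence
\begin{equation}\label{E.two}
\cL=(\partial\psi)^{m+1}\cL_2,\qquad\cL_2=\sum_{i=0}^{m+1}c_i\Big(\frac1{\partial\psi}\,\partial\Big)^i,\qquad c_i\in\varphi^*\C(\overline S).
\end{equation}

Suppose that $\psi$ is transcendental over $\C(S)$. We reach a contradiction in three steps.

\smallskip

{\it Step 1: a non-zero meromorphic vector field preserves $\cV$.} Let $\mathcal K$ be the differential field generated over $\C(S)$ by $\varphi^*\C(\overline S)$. We construct a derivation $\delta$ from $\mathcal K$ to the meromorphic functions on a smaller disc, which kills $\C(S)$, commutes with $\partial$, and has $\delta\psi\ne0$.

If $\psi$ is differentially transcendental over $\C(S)$, put $\delta\psi=1$ and $\delta\partial^i\psi=0$ for $i\ge1$. Otherwise the minimal differential equation of $\psi$ has some order $l\ge1$. Choose a non-zero local solution $\mu$ of its linearization at $\psi$, and put $\delta\partial^i\psi=\partial^i\mu$ for $i<l$. In both cases $\delta$ extends uniquely to $\mathcal K$. In the second case the linearized equation gives $\delta\partial^l\psi=\partial^l\mu$. So the derivation $\delta\partial-\partial\delta$ vanishes on $\C(S)$ and on a transcendence basis, and is zero.

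Put $\vartheta=(\delta\psi/\partial\psi)\,\partial$ and let $\varepsilon^2=0$. The homomorphisms $1+\varepsilon\delta$ and $1+\varepsilon\vartheta$ agree on $\psi$, hence on $\varphi^*\C(\overline S)$. Applying the first to the coefficients of $\cL_2$ therefore has the same effect as conjugating $\cL_2$ by the second. But $1+\varepsilon\delta$ fixes the coefficients of $\cL$. By \eqref{E.two}, this conjugate of $\cL_2$ is a unit times $\cL$. So $\cL(f+\varepsilon\vartheta f)=0$ for $f\in\cV$, which means that $\vartheta\cV\subset\cV$.

\smallskip

{\it Step 2: the monodromy on $\cV$ is solvable.} The meromorphic vector fields preserving $\cV$ form the Lie algebra
$$
\mathfrak s=\{X\in\End\cV:\ (Xf)\,dg=(Xg)\,df\ \hbox{ for all }f,g\in\cV\}.
$$
It is non-zero by Step 1. By analytic continuation it is normalized by the monodromy group.

Suppose that $\mathfrak s$ contains a copy of $\mathfrak{sl}_2$. A non-zero vector field kills only the constants, so all highest weight vectors in $\cV$ are constant. Then $\cV=\C$, which is false. Hence $\mathfrak s$ is solvable.

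Commuting vector fields in one variable are proportional over $\C$. So the last non-zero term of the derived series of $\mathfrak s$ is a line $\C X$. The eigenspaces of $X$ on $\cV$ are one-dimensional, so the centralizer of $X$ in $\End\cV$ is commutative. The monodromy group acts on $\C X$ through a character, whose kernel lies in this centralizer. The group is therefore solvable.

\smallskip

{\it Step 3.} By Step 2 and (H2), the monodromy on $E$ is finite. Choose two real linear forms which are independent on $E$, and let $f_1,f_2$ be their values on $\beta$. The function $h=df_1/df_2$ is non-constant and real on $I$. It has finitely many branches, so by \eqref{E.nilsson} it is algebraic over $\C(S)$. The identity $\bar h\circ\varphi=h$ now shows that $\psi$ is algebraic over $\C(S)$, a contradiction.

\smallskip

Thus the graph of $\varphi$ lies on an irreducible algebraic curve in $S\times\overline S$. Exchanging the two factors is an antiholomorphic involution of $S\times\overline S$. It fixes the infinitely many points $(t,t)$, $t\in I$, of this curve, so it preserves the curve. We replace $S$ by a suitable open subset of its normalization.

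We may therefore assume that $S$ has an antiholomorphic involution $\iota$ fixing $I$ pointwise. We lift $\iota$ to $\tilde S$ so that it still fixes $I$. By analytic continuation,
\begin{equation}\label{E.reflect}
\beta(\iota t)=\overline{\beta(t)}\qquad\hbox{for all }t\in\tilde S .
\end{equation}

In particular $\beta^+(t)=\overline{\beta^-(\iota t)}$. The involution extends to the compactification of $S$, so it sends small sectors into sectors. Hence $\beta^+$ is bounded on sectors. It remains to prove that $E\subset W\oplus\overline W$.

\medskip

{\bf Two Hodge structures along the arc}. From \eqref{E.reflect} we get
$$
\beta(\iota\gamma\iota\,t)=\rho(\gamma)\beta(t)+n_\gamma ,
$$
so $\rho(\iota\gamma\iota)=\rho(\gamma)$ on $E$. By (H2) there is a projector $e$ of $H_\C$ onto $E$ which commutes with the monodromy. It satisfies
$$
e\rho(\gamma)=\rho(\gamma)e=\rho(\iota\gamma\iota)e .
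$$
Thus $e$ is a global flat section both of $\End(H_\C)$ and of $\Hom(H_\C,\iota^*H_\C)$. The local system $\iota^*H_\Z$ carries a polarizable variation of Hodge structure with Hodge subbundle $\overline{\cF_{\iota t}}$. It is the homology of the conjugate abelian scheme.

Let $\pi(t)$ be the projector of $H_\C$ onto $\cF_t$ along $\overline{\cF_t}$. The corresponding projector for $\iota^*H_\C$ is $1-\pi(\iota t)$. We apply (H3) to $e$ in each of the two variations. It shows that the Hodge components
$$
\pi(t)\,e\,(1-\pi(t))\qquad\hbox{and}\qquad\pi(\iota t)\,e\,\pi(t)
$$
are independent of $t$. On $I$ we have $\iota t=t$, and their sum is $\pi(t)e$.

So for $v\in E$ the vector $v_1=\pi(t)v$ is independent of $t\in I$. It lies in $\cF_t$ for all $t\in I$. Since $\cF$ is holomorphic, it lies in $\cF_t$ for all $t$, that is, $v_1\in W$. The same applies to $\bar v\in E$, and gives $v-v_1=\overline{\pi(t)\bar v}\in\overline W$.

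This proves \eqref{E.goal}, and with it Lemma \ref{L.arc} and Theorem \ref{T.unitary}.\qed

\appendix
\section{Specialization of formal exponents}

We prove Lemma \ref{L.formal}. Let $\Omega$ be an uncountable algebraically closed field containing the countable field $k$. Let $R\subset\Omega$ be the set of residues $\Res e$ of the solutions $(w,e)$ of \eqref{E.formal} with coefficients in $\Omega$.

\subsection{The generic equation}

The set $R$ is finite. Each solution spans a rank one submodule of the differential module $\Omega((z))^m$, with derivation $d/dz-B$. By the Jordan--H\"older theorem these submodules fall into at most $m$ isomorphism classes.

Fix a solution $(w,e)$, and let $(w_1,e_1)$ be another one in the same class. Then $e_1=e+f'/f$ for some non-zero $f\in\Omega((z))$, and $fw_1$ solves $y'-By=-ey$. The solutions of this linear system form an $\Omega$-space of dimension at most $m$, so their orders take at most $m$ values. Since $\Res e_1=\Res e+\ord(fw_1)$, we get $|R|\le m^2$.

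\subsection{Truncation and spreading out}

Let $l\ge1$ bound the order of the pole of $B$. By looking at a coordinate of $w$ which is a unit, we see that $e$ also has a pole of order at most $l$. For $j\ge0$ consider the truncated pairs
$$
w=\sum_{i=0}^{j+l}w_iz^i,\quad w_0\ne0,\qquad e=\sum_{i=-l}^{j}e_iz^i,
$$
which satisfy \eqref{E.formal} modulo $z^{j+1}$. They form a scheme of finite type over $S$. Its image under the coordinate $e_{-1}$ is a constructible set $\mathcal R_j\subset S\times\mathbb A^1$. The $\mathcal R_j$ decrease with $j$. Each of them contains $(t,\Res e)$ for every solution of every specialized equation.

Let $R^{(j)}\subset\Omega$ be the set of $\Omega$-points of the generic fibre of $\mathcal R_j$. A countable system of polynomial equations is solvable in $\Omega$ as soon as each finite subsystem is. The condition $w_0\ne0$ can be written as one equation with auxiliary unknowns. Hence $\bigcap_jR^{(j)}=R$.

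Each $R^{(j)}$ is finite or cofinite in $\Omega$. They cannot all be cofinite, because $\Omega$ is uncountable and $R$ is finite. So they are eventually finite, and $R^{(j)}=R$ for some $j$. In particular the elements of $R$ are algebraic over $k$. After refining they are regular functions on $S$, and $\mathcal R_j$ is contained in the union of their graphs. This proves the lemma.\qed

\end{document}
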